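# Exact asymptotics for dense exponential random graphs and subgraph upper tails

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the normalizing constant of every ferromagnetic dense exponential random graph model, with relative error smaller than any prescribed power of $1/n$. Critical points and points of phase coexistence are included. There are three applications. We find the upper tail of a regular subgraph count in $G(n,p)$ up to a factor $1+o(1)$, throughout the interior of the Lubetzky–Zhao replica symmetric phase. We disprove the phase-mixture conjecture of Bianchi, Collet and Magnanini at every point of the edge–triangle coexistence curve. Finally, we characterize the ferromagnetic families whose parameters can be estimated consistently from one graph.

## 1. Introduction

Let $t(H,W)$ be the homomorphism density of a simple graph $H$ in a graphon $W$, and put $\bar W=t(K_2,W)$. We identify a graph on $[n]$ with its step graphon, and a number $u$ with the constant graphon. A *Hamiltonian* is a finite sum $T=\sum_H\beta_H\,t(H,\cdot)$ over graphs without isolated vertices. The empty graph supplies constants, and a product of Hamiltonians is a Hamiltonian.

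The exponential random graph model (ERGM) on simple graphs with vertex set $[n]$ is
$$P_T(x)=\frac{e^{n^2T(x)}}{Z_n(T)},\qquad Z_n(T)=\sum_x e^{n^2T(x)} .$$
It is *ferromagnetic* if $\beta_H\ge0$ whenever $H$ has at least two edges. Write
$$I(u)=\tfrac12\big[u\log u+(1-u)\log(1-u)\big],\qquad \Psi_T(W)=T(W)-\int I(W),\qquad L_T(u)=T(u)-I(u).$$

### 1.1 Previous results

**The normalizing constant.** Chatterjee and Diaconis [CD] proved $\log Z_n=n^2\max\Psi_T+o(n^2)$. Chatterjee and Dembo [CDe] reduced the error to $O(n^{9/5}\log^{1/5}n)$, and the mean-field bounds of Eldan [E] and Augeri [A] together give $O(n^{3/2})$. To my knowledge, $Z_n$ was not known up to a factor $1+o(1)$ for any fixed model with a triangle term.

**Behaviour within a phase.** Mukherjee and Xu [MX] found the edge-count limit laws of the two-star model. Noncritical central limit theorems for other models are in [BCM, FLSZ, W, MW]. Liu, Shao, Shi and Xu [LSSX] and Miao and Zhao [MZ] recently found the fluctuations at single-phase critical points. These results do not determine the weights of coexisting phases, except where symmetry forces them. For the edge–triangle model, [BCM, Conjecture 3.3] predicts that both phases have explicit positive limiting weights.

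**Upper tails.** For fixed $p$, Chatterjee and Varadhan [CV] reduced the leading term of $\log P(t(H,G(n,p))\ge r^{e_H})$ to a variational problem. For regular $H$, Lubetzky and Zhao [LZ] determined exactly when its optimizer is constant. Sharper estimates are known for moderate deviations [FMN, GGS], which do not reach a fixed $r>p$.

**Estimation.** Chatterjee and Diaconis showed that very different parameters can give the same graph limit. Both parameters of the two-star model are nevertheless estimable [MX]. Mukherjee, Sen and Wu [MSW] study pseudolikelihood in cubic models and identify the homogeneous ferromagnetic regime as a difficult case.

### 1.2 Results

Let $v_H,e_H,\triangle_H$ count the vertices, edges and triangles of $H$. Let $d_i$ be its degrees and $s_H=\sum_i\binom{d_i}2$ its number of two-stars. For $0<u<1$, put $\nu=u(1-u)$ and
$$a_T(u)=2\sum_H\beta_Hs_Hu^{e_H-2},\qquad b_T(u)=6\sum_H\beta_H\triangle_Hu^{e_H-3},$$
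$$\kappa_T(u)=\sum_H\beta_H\Big(\sum_{\{i,j\}\notin E(H)}u^{e_H-\operatorname{codeg}(i,j)}-\binom{v_H}2u^{e_H}\Big),$$
$$T_u^\bullet(y)=\sum_H\beta_H\sum_{i\in V(H)}u^{e_H-d_i}(y^{d_i}-u^{d_i}).$$
The inner sum in $\kappa_T$ is over pairs of distinct nonadjacent vertices. Thus $E\,T(G(n,u))=T(u)+\kappa_T(u)/n+O(n^{-2})$.

These four quantities are linear in $T$. Considering disjoint unions shows that each obeys a product rule such as $a_{ST}(u)=S(u)a_T(u)+T(u)a_S(u)$. Hence, for every Hamiltonian $S$,
$$\text{all four, evaluated at }u,\text{ vanish on }(S-S(u))^2.\tag{1}$$
Define
$$\Gamma_T(u)=-\tfrac12\log(1-\nu a_T(u))-\tfrac12\nu a_T(u)+\tfrac1{12}\nu^3b_T(u)^2,$$
$$A_T(u)=\tfrac12\log(1-u)+uT'(u)+\kappa_T(u)+\Gamma_T(u).$$
The expression $\Gamma_T$ also occurs in the critical drift correction of [MZ].

Call $T$ *admissible* if the following two conditions hold.

* **(A1)** Every maximizer of $\Psi_T$ is constant.
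* **(A2)** For each maximizer $u$ there is $c>0$ such that $T_u^\bullet(y)-2I(y)+2I(u)\le-c(y-u)^2$ for all $y\in[0,1]$.

The set $\mathcal M$ of maximizers is then a finite subset of $(0,1)$, because $L_T$ is analytic with $L_T'(0+)=+\infty$ and $L_T'(1-)=-\infty$.

Call $T$ *stable* if it is admissible, $\mathcal M=\{u\}$, and $L_T''(u)<0$. If $T$ is near a stable $T_0$, then $L_T$ has a unique critical point $u(T)$ near the maximizer of $T_0$, and $u(T)$ is analytic in $T$. "Near" refers to the coefficients on an arbitrary fixed finite list of graphs.

**Theorem 1 (normalizing constant).**

(a) Every ferromagnetic Hamiltonian is admissible.

(b) Every stable $T_0$ has a neighbourhood on which there are analytic functions $B_0,B_1,\dots$ such that, for every $k$, uniformly in $T$ and with $u=u(T)$,
$$\log Z_n(T)=n^2L_T(u)+nA_T(u)+\sum_{j=0}^kB_j(T)n^{-j}+O(n^{-k-1}).\tag{2}$$

(c) Let $T$ be admissible and put $T^z=T-(\bar W-z)^2$. Then $T^u$ is stable for each $u\in\mathcal M$. For small $\varepsilon>0$,
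$$Z_n(T)=\big(1+O(e^{-cn^2})\big)\sum_{u\in\mathcal M}Z_{n,u},\qquad Z_{n,u}=\frac n{\sqrt\pi}\int_{u-\varepsilon}^{u+\varepsilon}Z_n(T^z)\,dz,$$
and (2) applies uniformly to the integrands. The phase weights are
$$P_T(|\bar X-u|<\varepsilon)=Z_{n,u}/Z_n(T)+O(e^{-cn^2}).$$
In all cases $\log Z_{n,u}=n^2L_T(u)+nA_T(u)+o(n)$. If $L_T''(u)<0$, then $Z_{n,u}\sim C_u\,e^{n^2L_T(u)+nA_T(u)}$, with $C_u$ given in (5).

Each $B_j$ is the integral over $[0,1]$ of a rational function produced by the terminating recursion of Section 4. We do not give closed forms for these coefficients.

Next put $D_p(y)=y\log\frac yp+(1-y)\log\frac{1-y}{1-p}$.

**Theorem 2 (upper tails).** Let $H$ have maximum degree $d\ge2$, and let $0<p<r<1$. Suppose that for some $\varepsilon>0$,
$$D_p(y)\ge D_p(r)+\frac{D_p'(r)}{dr^{d-1}}(y^d-r^d)+\varepsilon(y-r)^2\qquad(0\le y\le1).\tag{3}$$
Put $\lambda=D_p'(r)/(2e_Hr^{e_H-1})$ and $\mathcal A=\kappa_{\lambda t(H,\cdot)}(r)+\Gamma_{\lambda t(H,\cdot)}(r)$. Then
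$$P\big(t(H,G(n,p))\ge r^{e_H}\big)=\frac{C+o(1)}n\exp\Big\{-\binom n2D_p(r)+n\mathcal A\Big\},$$
where $C>0$ is identified in Section 6.

For $d$-regular $H$, the replica symmetric phase of [LZ] is exactly the set where (3) holds with $\varepsilon=0$. Condition (3) holds throughout its interior. To see this, take $p'<p$ with $(p',r)$ in the phase. Then $D_p(y)=D_{p'}(y)-cy+\text{const}$ with $c>0$, and
$$y-r\le \frac{y^d-r^d}{dr^{d-1}}-c'(y-r)^2\qquad(0\le y\le 1)$$
for some $c'>0$. For triangles, with $\ell=\log\frac{r(1-p)}{p(1-r)}$, the second-order coefficient is
$$\mathcal A=-\frac\ell2-\frac12\log\big(1-(1-r)\ell\big)+\frac{(1-r)^3\ell^2}{12r}.$$

**Theorem 3 (phase selection).** Let $T=\frac h2t(K_2,\cdot)+\frac\alpha6t(K_3,\cdot)$, with $\alpha>0$, have two maximizers $u_1<u_2$. For small $\varepsilon$ there is $C>0$ such that
$$P_T(|\bar X-u_2|<\varepsilon)\sim Ce^{-n\Delta},\qquad \Delta=A_T(u_1)-A_T(u_2)\ge\tfrac7{96}\,\alpha(u_2^3-u_1^3).$$
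Thus $\bar X\to u_1$ in probability, and [BCM, Conjecture 3.3] fails on the whole coexistence curve.

**Theorem 4 (estimation).**

(a) Two stable models are mutually contiguous if they have the same triple $(u,a_T(u),b_T(u))$. Otherwise their total variation distance tends to $1$.

(b) Let $H_1=K_2$, and let $H_2,\dots,H_k$ each have at least two edges. Consider $T=\sum_j\beta_jt(H_j,\cdot)$ for $\beta\in\Omega=\mathbb R\times[0,\infty)^{k-1}$.

* If the vectors $(e_{H_j},s_{H_j},\triangle_{H_j})$ are linearly independent, an explicit estimator has error $O_P(n^{-1/2})$ at every $\beta\in\Omega$.
* Otherwise no estimator is consistent throughout any nonempty open subset of $\Omega$.

For example, the edge–two-star–triangle model is estimable at all ferromagnetic parameters, while no such family with four or more statistics is estimable.

### 1.3 Method and quoted results

The mixture formula (4) uses a device of Mukherjee and Xu [MX]: add Gaussian noise to the order parameter and condition on the noisy value. The conditional model has no phase transition, and the transition moves into the density of the auxiliary variable. They apply this to the degrees in a quadratic model, where it makes the edges independent.

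We apply it to the edge density. The edges remain dependent, but the conditional law is again an ERGM, with a quadratic penalty, and it is stable. Quadratic penalties reduce criticality, coexistence and upper tails to (2).

To prove (2), we expand in centred subgraph counts, as in [DF]. We then use a moment recursion and an interpolation modelled on the loop equations of random matrix theory [BG]. The concentration argument follows Chatterjee [C], and the one-vertex localization has precedents in [BNN, MZ].

We quote the following results.

* Under $P_T$, the probability of being at cut distance more than $\eta$ from the maximizers of $\Psi_T$ is $O(e^{-c_\eta n^2})$. Ferromagnetic Hamiltonians satisfy (A1). See [CD, Theorems 3.2 and 4.1].
* For a set $\mathcal C$ closed in the cut metric, $\log P(G(n,p)\in\mathcal C)\le-\frac{n^2}2\inf_{\mathcal C}\int D_p(W)+o(n^2)$ [CV].
* Finner's inequality gives $t(H,W)\le(\int W^d)^{e_H/d}$ when $H$ has maximum degree $d$; see [LZ].
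* Homomorphism densities, also with vertex weights in $[0,1]$, are Lipschitz in the cut norm. Moreover $t(C_4,f)\le4\|f\|_\square$ when $|f|\le1$. See [L].
* The indicator of a bounded interval has integrable majorants and minorants with compactly supported Fourier transforms and arbitrarily close integrals [V].

## 2. The auxiliary variable

**Proof of Theorem 1(a).** We check (A2). Let $g(y)=T_u^\bullet(y)-2I(y)+2I(u)$. The weighted AM–GM inequality gives
$$u^{e_H-d_i}(y^{d_i}-u^{d_i})\le\frac{d_i}{e_H}(y^{e_H}-u^{e_H}),$$
with equality when $H=K_2$. Hence $g(y)\le2(L_T(y)-L_T(u))\le0$.

Let $y\ne u$. If some $H$ with $e_H\ge2$ has $\beta_H>0$, the first inequality is strict, since $H$ has a vertex with $0<d_i<e_H$. Otherwise $L_T$ is strictly concave and the second is strict.

Finally, $s_H\le\binom{e_H}2$ gives $a_T(u)\le T''(u)\le I''(u)=1/(2\nu)$. So $g''(u)=a_T(u)-1/\nu<0$, and (A2) follows by compactness. ∎

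**Proof of Theorem 1(c), assuming (b).** Let $X\sim P_T$, let $\xi$ be an independent standard normal variable, and put
$$\phi=\bar X+\frac{\xi}{\sqrt2\,n}.$$
The joint density of $(X,\phi)$ is $\frac n{\sqrt\pi}Z_n(T)^{-1}e^{n^2T^z(x)}$. Therefore
$$X\text{ given }\phi=z\text{ has law }P_{T^z},\qquad \phi\text{ has density }\frac n{\sqrt\pi}\frac{Z_n(T^z)}{Z_n(T)}.\tag{4}$$
Outside an event of probability $O(e^{-cn^2})$, $\bar X$ is within $\varepsilon/2$ of $\mathcal M$ and $|\phi-\bar X|<\varepsilon/2$. This gives the formulas for $Z_n(T)$ and the phase weights.

For $u\in\mathcal M$, the functional $\Psi_{T^u}=\Psi_T-(\bar W-u)^2$ has the unique maximizer $u$. Also $L_{T^u}''(u)\le-2$, and (A2) is unchanged by (1). Thus $T^u$ is stable.

Put $y=u(T^z)$, $f(z)=L_T(y)-(y-z)^2$ and $g(z)=A_{T^z}(y)$. The integrand in $Z_{n,u}$ is
$$\exp\{n^2f(z)+ng(z)+B_0(T^z)+O(1/n)\}.$$
On the interval of integration, $f$ has its unique maximum $L_T(u)$ at $z=u$, and $g(u)=A_T(u)$ by (1). Continuity of $g$ gives the upper bound with error $o(n)$. Integrating over $|z-u|\le1/n$ gives the lower bound.

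Differentiating $L_T'(y)=2(y-z)$ gives $f''(u)=2L_T''(u)/(2-L_T''(u))$. When this is negative, Laplace's method yields the last assertion, with
$$C_u=\sqrt{\frac2{|f''(u)|}}\;\exp\Big\{B_0(T^u)+\frac{g'(u)^2}{2|f''(u)|}\Big\}.\tag{5}$$
∎

**Proof of Theorem 3.** Put $x(u)=\alpha u^2(1-u)$, so that $L_T''=(2x-1)/(2\nu)$. Then $x_i:=x(u_i)\le\frac12$, while $x>\frac12$ somewhere between $u_1$ and $u_2$. Since $x$ is unimodal with peak at $2/3$, we have $u_1<2/3<u_2$. A degenerate maximum would require $L_T''=L_T'''=0$, hence $x'=0$. So both maxima are nondegenerate, and Theorem 1(c) gives the asymptotic formula.

Here $a_T=\alpha u$, $b_T=\alpha$ and $uT'+\kappa_T=0$. At a critical point, $\frac12\log(1-u)=-L_T(u)-\alpha u^3/3$. With $G(x)=-\frac12\log(1-x)-\frac x2$, this gives
$$A_T(u_i)=-\max L_T-\frac{\alpha u_i^3}3+G(x_i)+\frac{\alpha^2u_i^3(1-u_i)^3}{12}.$$
Let $w=\alpha(u_2^3-u_1^3)$. Then
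$$x_2-x_1=\alpha(u_2^2-u_1^2)-w\le w/u_2-w\le w/2.$$
Since $0\le G'\le\frac12$ on $[0,\frac12]$, we get $G(x_2)-G(x_1)\le w/4$. From $u_1$ to $u_2$, the last term of $A_T$ increases by at most
$$\frac w{12}\,\alpha(1-u_2)^3=\frac w{12}\,x_2\Big(\frac{1-u_2}{u_2}\Big)^2\le\frac w{96}.$$
Hence $\Delta\ge w(\frac13-\frac14-\frac1{96})=7w/96$. ∎

## 3. Concentration in a stable model

In Sections 3 and 4, $T_0$ is stable with maximizer $u_0$, and $T$ ranges over a small neighbourhood of $T_0$. Write $u=u(T)$, $a=a_T(u)$, $b=b_T(u)$ and $P=P_T$. All estimates are for large $n$ and are uniform in $T$. Stability gives
$$1-\nu a\ge c,\qquad 1-2\nu T''(u)\ge c.\tag{6}$$

Put $R=T-T(u)-T'(u)(\bar W-u)$. Since $T'(u)=I'(u)$,
$$Z_n(T)=e^{n^2L_T(u)}(1-u)^{n/2}\,E_{G(n,u)}e^{n^2R}.\tag{7}$$

Let $Y_{ij}=X_{ij}-u$ for $i\ne j$, and $Y_{ii}=0$. View an edge set $F\subseteq E(K_n)$ as a graph without isolated vertices, and put $Y^F=\prod_{e\in F}Y_e$. Group the maps $V(H)\to[n]$ by the vertices they identify, use $X_e^2=X_e$, and substitute $X_e=u+Y_e$. This gives
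$$n^2R(X)=\sum_Fh_FY^F,\qquad h_F=n^{2-v_F}c_F(1/n).\tag{8}$$
Here $c_F$ is a polynomial depending only on the isomorphism type of $F$. Its coefficients are polynomials in $u$ and the coefficients of $R$. It vanishes unless $v_F,e_F\le q$, where $q$ depends only on the list of graphs.

The constant term of $c_F$ comes from injective maps: each copy of $F$ in $H$ contributes $|\operatorname{Aut}F|\,u^{e_H-e_F}$ times the coefficient of $H$ in $R$. Writing $\wedge$ for the two-star, we obtain
$$c_{K_2}(0)=0,\quad c_\wedge(0)=a,\quad c_{K_3}(0)=b,\quad c_{2K_2}(0)=2\tilde a,\qquad\text{where }2a+\tilde a=2T''(u).$$
Taking the $G(n,u)$ expectation in (8) gives $h_\emptyset=n(\kappa_T(u)+uT'(u))+O(1)$.

Let $\partial_eG=G|_{X_e=1}-G|_{X_e=0}$. Every Hamiltonian $S$ has an expansion of the form (8), so
$$\|\partial_e(n^2S)\|_\infty\le C,\qquad\sum_{f\ne e}\|\partial_f\partial_e(n^2S)\|_\infty\le C.\tag{9}$$
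Put $\theta_e=\partial_e(n^2R)=\sum_{F\ni e}h_FY^{F-e}$. Given all other edges, $e$ is present with probability
$$\pi_e=u+m(\theta_e),\qquad m(\theta)=\frac{ue^\theta}{1-u+ue^\theta}-u=\nu\theta+O(\theta^2).$$
Note that $|m(\theta)|\le|\theta|$ and $c\le\pi_e\le1-c$. If $z$ does not depend on $X_e$, conditioning gives
$$E[z(X_e-\pi_e)G]=E[z\pi_e(1-\pi_e)\partial_eG]=E[z(1-X_e)\pi_e\partial_eG].\tag{10}$$

For nonempty $J\subseteq[n]$, put $\delta_J=\frac1n\sum_k\prod_{j\in J}Y_{jk}$. Write $\delta_i=\delta_{\{i\}}$ and $\bar\delta=\frac1n\sum_i\delta_i$.

**Lemma 5.** For every $\varepsilon>0$ there is a neighbourhood of $T_0$ on which, with probability at least $1-e^{-cn}$,
$$\|Y\|_{\rm op}\le\varepsilon n\quad\text{and}\quad\max_i|\delta_i|\le\varepsilon.$$

*Proof.* Fix a small $\eta>0$. The event $\|X-u_0\|_\square>\eta$ has probability $O(e^{-cn^2})$ under $P_{T_0}$. The same holds for nearby $T$, because $dP_T/dP_{T_0}\le e^{2n^2\|T-T_0\|_\infty}$. The first claim follows from $(\|Y\|_{\rm op}/n)^4\le t(C_4,Y)\le4\|Y\|_\square$.

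Now take $T$ within $\eta$ of $T_0$. Condition on the graph $X-i$, assuming it is within $2\eta$ of $u_0$ in cut norm. Let $i$ have degree $y(n-1)$.

Maps sending at least two vertices of $H$ to $i$ contribute $O(1)$ to $n^2T$. Maps sending only the vertex $w$ to $i$ count copies of $H-w$ in which the neighbours of $w$ lie in the neighbourhood of $i$. By the weighted counting lemma, they contribute
$$n\beta_H\big(u_0^{e_H-d_w}y^{d_w}+O(\eta)\big),$$
uniformly in that neighbourhood. After counting neighbourhoods, the conditional probability of $y$ is proportional to
$$\exp\big\{n\big[(T_0)^\bullet_{u_0}(y)-2I(y)+O(\eta)\big]\big\}.$$
By (A2), $|y-u_0|>\varepsilon/2$ has conditional probability at most $e^{-cn}$ when $\eta$ is small. A union bound over $i$ finishes the proof. ∎

**Lemma 6.** Put $\zeta=n^{-1/2}\log n$. There is a neighbourhood of $T_0$ on which, with probability at least $1-e^{-c\log^2n}$,
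$$\max_e|\theta_e|\le C\zeta,\qquad\max_e\big|\partial_e(n^2t(H,X))-2e_Hu^{e_H-1}\big|\le C\zeta$$
for every $H$ in the list.

*Proof.* **Step 1: approximate equations.** Fix $i\in J$ with $|J|\le q$, and put
$$\Xi=\sum_{k\ne i}(X_{ik}-\pi_{ik})\prod_{j\in J\setminus i}Y_{jk}.$$
The products involve no edge at $i$, and $|\partial_{ik}\Xi|\le C$ by (9). Thus (10) gives $|E\,\Xi e^{s\Xi}|\le C|s|n\,Ee^{s\Xi}$ for $|s|\le1$. Integrating, $Ee^{s\Xi}\le e^{Cs^2n}$.

Set $\theta_{ii}=0$. Markov's inequality and a union bound show that, with the required probability, for all such $i$ and $J$,
$$\delta_J=\frac1n\sum_km(\theta_{ik})\prod_{j\in J\setminus i}Y_{jk}+O(\zeta).\tag{11}$$
We work on this event and on that of Lemma 5. The constants below do not depend on $\varepsilon$. Let $\|\cdot\|$ be the root mean square norm on $\mathbb R^n$, and put $\Theta=\max_i\|\theta_{i\cdot}\|$. By (11), $|\delta_J|\le\Theta+C\zeta$.

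**Step 2: the nonlinear terms.** By (8), for $i\ne k$,
$$\theta_{ik}=a(\delta_i+\delta_k)+\tilde a\bar\delta+\rho_{ik}+O(1/n).\tag{12}$$
Here $\rho_{ik}$ is a bounded linear combination of rooted densities $t_{ik}(F)$. Each $F$ has two nonadjacent roots, at least two edges, and no isolated non-root vertex. The density $t_{ik}(F)$ averages the product of $Y$ along the edges of $F$ over all maps sending the roots to $i$ and $k$. We claim that
$$\|t_{i\cdot}(F)\|\le C(\varepsilon\Theta+\zeta).\tag{13}$$

Suppose first that all non-root vertices have degree one. Then $t_{ik}(F)$ is a product of at least two factors from $\delta_i,\delta_k,\bar\delta$. One factor is at most $\varepsilon$ in absolute value and another is at most $\Theta+C\zeta$, so (13) holds.

Otherwise some non-root vertex $w$ has distinct neighbours $w_1,w_2$, and we may assume that $w_1$ is not the first root. Sum over the image of $w$ first, and bound the remaining edges by $1$. Jensen's inequality gives
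$$\|t_{i\cdot}(F)\|^2\le\operatorname{avg}\delta_J^2+O(1/n).$$
The average is over injective placements of $V(F)\setminus w$ with first root at $i$, and $J$ is the image of the neighbourhood of $w$.

Fix all images except the image $j$ of $w_1$, and let $l$ be the image of $w_2$. Apply (11) with $l$ in place of $i$. It gives $\delta_J=\frac1n(Yg)_j+O(\zeta)$, where the vector $g$ does not depend on $j$ and $\|g\|\le\Theta$. Since $\|Y\|_{\rm op}\le\varepsilon n$, averaging over $j$ proves (13).

**Step 3: closing the estimate.** For small $\varepsilon$, (12) and (13) give
$$\Theta\le C\big(\max_i|\delta_i|+\zeta\big)\le C'\varepsilon.$$
Use (11) with $J=\{i\}$, together with $m(\theta)=\nu\theta+O(\theta^2)$ and $\Theta^2\le C'\varepsilon\Theta$. This gives
$$(1-\nu a)\delta_i=\nu(a+\tilde a)\bar\delta+O(\varepsilon\Theta+\zeta).$$
Averaging over $i$ and using (6) shows that $\bar\delta=O(\varepsilon\Theta+\zeta)$. The same bound follows for every $\delta_i$. Thus $\Theta\le C(\varepsilon\Theta+\zeta)$, and a small fixed $\varepsilon$ gives $\Theta\le C\zeta$.

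Consequently $\delta_J=O(\zeta)$ for $1\le|J|\le q$. Up to $O(1/n)$, both quantities in the lemma are bounded combinations of rooted densities with at least one edge. Summing over one non-root vertex first shows that each of these is $O(\zeta)$. ∎

## 4. The moment recursion

Put $\mu_F=EY^F$. By exchangeability, it depends only on the isomorphism type of $F$.

**Lemma 7.** For every nonempty $F$ and every $k\ge0$,
$$\mu_F=\sum_{j=1}^k\mu_F^{(j)}n^{-j}+O(n^{-k-1}).$$
The coefficients are polynomials in $u$, the coefficients of $R$, $(1-\nu a)^{-1}$ and $(1-2\nu T''(u))^{-1}$. Moreover,
$$\mu_\wedge^{(1)}=\frac{\nu^2a}{1-\nu a},\qquad\mu_{K_3}^{(1)}=\nu^3b,\qquad\mu_F^{(1)}=0\quad\text{if }v_F\ge4.\tag{14}$$

*Proof.* **Step 1: large graphs have small moments.** Condition on the edges outside $F$. Relative to independent Bernoulli$(u)$ edges, the conditional density is proportional to
$$\exp\Big(\sum_{\emptyset\ne F'\subseteq F}g_{F'}Y^{F'}\Big).$$
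By (8), $g_{F'}=0$ if $e_{F'}>q$, $g_{F'}=O(1/n)$ if $e_{F'}\ge2$, and $g_{\{e\}}=\theta_e+O(1/n)$.

Expand the exponential. A term with fewer than $e_F/q$ factors misses an edge of $F$, so it is orthogonal to $Y^F$ under the product measure. The $g_{F'}$ are always bounded, and they are $O(\zeta)$ on the event of Lemma 6. Hence
$$|\mu_F|\le C_F\,\zeta^{e_F/q}.\tag{15}$$

**Step 2: a triangular system.** Fix $e=ij\in F$. We have $\mu_F=E[m(\theta_e)Y^{F-e}]$. Taylor's theorem and Lemma 6 give
$$\mu_F=\sum_{l=1}^{2k+2}\frac{m^{(l)}(0)}{l!}\sum_{F_1,\dots,F_l\ni e}h_{F_1}\cdots h_{F_l}\,E\big[Y^{F-e}Y^{F_1-e}\cdots Y^{F_l-e}\big]+O(n^{-k-1}).\tag{16}$$

For a vertex $x\notin e$, let $n_x$ be the number of graphs among $F,F_1,\dots,F_l$ that contain $x$. Call $o=\sum_{x\notin e}(n_x-1)_+$ the *overlap* of the tuple. The tuples fall into finitely many orbits under permutations fixing $V(F)$ pointwise.

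A tuple of overlap $o$ uses $\sum_t(v_{F_t}-2)-o$ vertices outside $V(F)$. By (8), the total weight of its orbit is therefore $n^{-o}$ times a polynomial in $1/n$. There is a further factor $1/n$ if some $F_t=\{e\}$, because $c_{K_2}(0)=0$. The identity $Y_f^2=\nu+(1-2u)Y_f$ reduces every expectation in (16) to moments $\mu_{F'}$, where $\mu_\emptyset=1$.

Only orbits with $o=0$ and no $F_t=\{e\}$ can have weight of order one. For these, the product is $Y^{F'}$, where $F'$ is the edge-disjoint union of $F-e$ and the graphs $F_t-e$. We have $e_{F'}>e_F$ unless $l=1$ and $e_{F_1}=2$.

In that remaining case, $e$ is replaced by a new pendant edge at $i$, a new pendant edge at $j$, or a new isolated edge. The limiting weights are $\nu a$, $\nu a$ and $\nu\tilde a$. Each resulting graph either has more vertices than $F$ or is isomorphic to $F$. Let $\Lambda$ be the total limiting weight of those isomorphic to $F$. Then
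$$\Lambda=0,\quad\nu a,\quad\text{or}\quad2\nu T''(u),$$
according as $e$ has zero, one or two endpoints of degree one in $F$. By (6), $1-\Lambda\ge c$.

Write $F'\succ F$ if $(e_{F'},v_{F'})$ is lexicographically larger than $(e_F,v_F)$. We have shown that
$$(1-\Lambda)\mu_F=\sum_{F'\succ F}p_{F'}\,\mu_{F'}+\frac1n\sum_{F'}Q_{F'}(1/n)\,\mu_{F'}+O(n^{-k-1}).\tag{17}$$
Both sums are finite. The $p_{F'}$ do not depend on $n$, and the $Q_{F'}$ are polynomials. All their coefficients are polynomials in $u$ and the coefficients of $R$.

**Step 3: solving the system.** We use induction on $k$. For $k=0$, the second sum with its prefactor is $O(1/n)$. For $k\ge1$, the induction hypothesis expands it to the required accuracy.

If $e_F\ge q(2k+3)$, then (15) gives the expansion with zero coefficients. Finitely many graphs remain. Treat them in decreasing order of $\succ$, using (17). This proves the expansion and computes each coefficient in finitely many steps.

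**Step 4: the first coefficients.** Let $e_F\ge2$. Every nonempty moment is $O(1/n)$, so the second term of (17) is $Q_\emptyset(0)/n+O(n^{-2})$. We can find $Q_\emptyset(0)$ by evaluating the sum in (16) under $G(n,u)$, where all nonempty moments vanish.

In a nonzero term, every edge that occurs does so at least twice. Thus every vertex outside $e$ that occurs has $n_x\ge2$, and $F$ contains at least one such vertex. A term of order $1/n$ therefore has exactly one such vertex, with $n_x=2$, and has no $F_t=\{e\}$. This forces $l=1$, $F_1=F$ and $v_F=3$. Hence $Q_\emptyset(0)$ is $\nu^2a$ for the two-star, $\nu^3b$ for the triangle, and zero otherwise.

Every graph $F\succ K_3$ now has $\mu_F^{(1)}=0$, by downward induction. It follows that $\mu_{K_3}^{(1)}=\nu^3b$.

If $e_F=2$, then $F$ has a leaf outside $e$, and this vertex remains a leaf in every graph of the first sum in (17). So no triangle occurs in that sum. We obtain first $\mu_{2K_2}^{(1)}=0$, and then $(1-\nu a)\mu_\wedge^{(1)}=\nu^2a$. ∎

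**Proof of Theorem 1(b).** For $0\le s\le1$, put $T_{[s]}=sT+(1-s)I'(u)\bar W$. This Hamiltonian has the same critical point $u$, and $R$ is replaced by $sR$.

A convex combination of stable Hamiltonians with a common maximizer is stable. So $(T_0)_{[s]}$ is stable for every $s$. By compactness of $[0,1]$, Lemma 7 holds for $T_{[s]}$ uniformly in $s$ and in $T$ near $T_0$. Differentiating in $s$ gives
$$\log E_{G(n,u)}e^{n^2R}=\int_0^1E_{T_{[s]}}[n^2R]\,ds=h_\emptyset+\sum_F\frac{(n)_{v_F}}{|\operatorname{Aut}F|}\,h_F\int_0^1\mu_F(T_{[s]})\,ds.$$
The sum runs over finitely many nonempty isomorphism types, and $(n)_v$ is the falling factorial.

Insert Lemma 7. The resulting coefficients are integrals of rational functions of $s$ whose denominators stay away from zero, so they are analytic in $T$. By (14), the coefficient of $n$ is
$$\kappa_T(u)+uT'(u)+\int_0^1\Big(\frac a2\cdot\frac{s\nu^2a}{1-s\nu a}+\frac b6\cdot s\nu^3b\Big)ds=\kappa_T(u)+uT'(u)+\Gamma_T(u).$$
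Together with (7), this proves (2). ∎

The applications need one more consequence. Let $\hat t_F$ be the average of $Y^{F'}$ over all copies $F'$ of $F$ in $K_n$.

**Lemma 8.**

(i) For each nonempty $F$, uniformly near $T_0$, we have $E\hat t_F^{\,2}=O(n^{-2})$. If $e_F\ge2$, then $\operatorname{Var}\hat t_F=O(n^{-3})$.

(ii) Let $T$ be stable, and let $S$ be a Hamiltonian with $S(u)=0\ne S'(u)$. Then $nS(X)$ converges to a normal law with variance $S'(u)^2/|L_T''(u)|$ and mean $\frac d{dx}A_{T+xS}(u(T+xS))\big|_{x=0}$.

*Proof.* (i) Two random copies of $F$ share $j$ vertices with probability $O(n^{-j})$. By Lemma 7, their joint moment is $O(n^{-2})$ if $j=0$ and $O(n^{-1})$ if $j=1$. This proves the first bound.

If $e_F\ge2$, the Hamiltonian $S(W)=t(F,W-u)$ has $S(u)=S'(u)=0$. So adding a small multiple of $S$ to $T$ changes neither $u$ nor $L_T(u)$. Apply (2), with an enlarged list of graphs, to $T\pm n^{-1/2}S$. We get
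$$\log Ee^{\pm n^{3/2}S(X)}=\pm\gamma\sqrt n+O(1)$$
for some $\gamma=\gamma(T)$. Hence $\operatorname{Var}S(X)=O(n^{-3})$. The difference $S(X)-\hat t_F$ is a constant plus a combination of the $\hat t_{F'}$ with coefficients $O(1/n)$, so its variance is $O(n^{-4})$.

(ii) We have $Ee^{xnS(X)}=Z_n(T+xS/n)/Z_n(T)$. The function $x\mapsto L_{T+xS}(u(T+xS))$ has first derivative $0$ and second derivative $S'(u)^2/|L_T''(u)|$ at $0$. So (2) gives convergence of the moment generating functions. ∎

## 5. Proof of Theorem 4

**The estimators.** Let $\hat u$ be the number of edges divided by $\binom n2$, and put $\hat\nu=\hat u(1-\hat u)$. For $F\in\{\wedge,K_3\}$, let $M_F$ be $n$ times the average of $\prod_e(X_e-\hat u)$ over the copies of $F$ in $K_n$. Define
$$\hat a=\frac{M_\wedge}{\hat\nu(\hat\nu+M_\wedge)},\qquad\hat b=\frac{M_{K_3}}{\hat\nu^3},$$
with arbitrary values when a denominator vanishes.

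Near a stable model, Lemma 8 gives $\hat u-u=O_P(1/n)$. It also shows that centring at $\hat u$ instead of $u$ changes the averages by $O_P(n^{-2})$. Thus $M_F=\mu_F^{(1)}+O_P(n^{-1/2})$, and (14) gives, uniformly,
$$\hat a=a+O_P(n^{-1/2}),\qquad\hat b=b+O_P(n^{-1/2}).\tag{18}$$
This proves the second assertion of (a).

**Consistency at all parameters.** Let $\beta\in\Omega$, and condition on the auxiliary variable $\phi$. With probability tending to one it is close to $\mathcal M$. By (4), we may then apply (18) to $T^\phi$.

Put $y=u(T^\phi)$. The added term in $T^\phi$ contains no two-star or triangle, so $a_{T^\phi}(y)=a_T(y)$ and $b_{T^\phi}(y)=b_T(y)$. Both $y$ and $\phi$ are within $O_P(1/n)$ of $\hat u$, so $L_T'(y)=2(y-\phi)=O_P(1/n)$. Therefore
$$\sum_j\beta_j\hat u^{e_{H_j}}\,(e_{H_j},s_{H_j},\triangle_{H_j})=\Big(\hat uI'(\hat u),\ \frac{\hat u^2\hat a}2,\ \frac{\hat u^3\hat b}6\Big)+O_P(n^{-1/2}).$$
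If the vectors are independent, drop the error term and solve by least squares. The solution is within $O_P(n^{-1/2})$ of $\beta$.

**Contiguity.** Suppose that the stable Hamiltonians $T$ and $T+S$ have the same triple. Then $S'(u)=a_S(u)=b_S(u)=0$, so $L_{T+sS}(u)$ and $A_{T+sS}(u)$ are affine in $s$. For small $\varepsilon>0$, (2) applies with the same $u$ at $s=-\varepsilon,0,1,1+\varepsilon$. The terms of order $n^2$ and $n$ cancel, and
$$E_T\Big(\frac{dP_{T+S}}{dP_T}\Big)^s=\frac{Z_n(T+sS)}{Z_n(T)^{1-s}Z_n(T+S)^s}=O(1)\qquad(s=-\varepsilon,\ 1+\varepsilon).$$
Hölder's inequality gives mutual contiguity, which completes (a).

**Impossibility.** Every nonempty open subset of $\Omega$ contains a stable interior point. To see this, vary $\beta_1$. Every maximizer is a subgradient of the convex function $\beta_1\mapsto\max L_T$, so uniqueness fails for only countably many $\beta_1$. Also, $L_T''$ does not depend on $\beta_1$ and has finitely many zeros, each of which is critical for just one value of $\beta_1$.

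Fix such a point. If the vectors are dependent, there is $\gamma\ne0$ for which $S=\sum_j\gamma_jt(H_j,\cdot)$ satisfies $S'(u)=a_S(u)=b_S(u)=0$. For small $\gamma$, the preceding computation takes place inside the neighbourhood where (2) holds. The distinct parameters $\beta$ and $\beta+\gamma$ then give contiguous laws, so no estimator is consistent at both. ∎

## 6. Proof of Theorem 2

As in the Bahadur–Rao theorem, we combine a change of measure with a local limit theorem.

**Lemma 9.** Let $T$ be stable, let $s_H>0$, and put $U=n^2(t(H,X)-u^{e_H})$. Let $\varphi$ be the limiting normal density of $U/n$ from Lemma 8. Then, for every bounded interval $J$,
$$nP(U\in J)\to\varphi(0)|J|,\qquad\text{and}\qquad\sup_xP(x\le U\le x+1)\le C/n.$$

*Proof.* Fix $M$, and let $\psi(\xi)=Ee^{i\xi U}$ for $|\xi|\le M$. Write $\partial_eU=\omega+\eta_e$, where $\omega=2e_Hu^{e_H-1}$. By Lemma 6, $\theta_e$ and $\eta_e$ are $O(\zeta)$ outside an event of probability smaller than any power of $1/n$.

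Put $w_e=e^{i\xi\partial_eU}-1$. Given weights $z_e$ that do not depend on $X_e$, define
$$V=\sum_ez_e(1-X_e)\pi_ew_e-\Xi,\qquad\Xi=\sum_ez_e(X_e-\pi_e).$$
On $\{X_e=0\}$, we have $\partial_e(Ge^{i\xi U})=e^{i\xi U}(w_eG+(1+w_e)\partial_eG)$. So (10) gives
$$|E[VGe^{i\xi U}]|\le\sum_eE|z_e\partial_eG|.$$
Taking $G=1$ and $G=V$, we obtain for every constant $\gamma$
$$|\gamma||\psi|\le E|V-\gamma|,\qquad|\gamma|^2|\psi|\le E|V-\gamma|^2+\sum_eE|z_e\partial_eV|.\tag{19}$$
Also, (10) gives $E\,\Xi^2\le\sum_eE|z_e\partial_e\Xi|$.

**Step 1: away from multiples of $2\pi/\omega$.** Take $z_e=1$ and put $w=e^{i\xi\omega}-1$. By (9), $|\partial_eV|\le C$ and $E\,\Xi^2\le Cn^2$. Taylor's theorem gives
$$\pi_ew_e=uw+\alpha_1\theta_e+\alpha_2\eta_e+O\big(|\xi|(\theta_e^2+\eta_e^2)\big),$$
where $\alpha_1,\alpha_2$ are bounded and deterministic.

Each of $\sum_eY_e$, $\sum_e(1-X_e)\theta_e$ and $\sum_e(1-X_e)\eta_e$ is a constant of size $O(n)$ plus a combination of the $\hat t_F$ with coefficients $O(n^2)$. By Lemma 8, each has $L^2$ norm $O(n)$. With $\gamma=\binom n2\nu w$, it follows that $\|V-\gamma\|_{L^2}\le Cn(1+|\xi|\log^2n)$. Thus (19) gives
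$$|\psi(\xi)|\le\frac{C(1+\xi^2\log^4n)}{n^2\,|e^{i\xi\omega}-1|^2}.\tag{20}$$

**Step 2: near nonzero multiples.** Suppose $\xi$ is within $n^{-1}\log^5n$ of a nonzero multiple of $2\pi/\omega$. Take $z_e=\eta_e$. On the event of Lemma 6, $w_e=i\xi\eta_e+O(n^{-1}\log^5n)$, so
$$V=i\xi u\,\Sigma-\Xi+O(\sqrt n\log^6n),\qquad\Sigma=\sum_e(1-X_e)\eta_e^2.$$
Again $|\partial_e\Xi|\le C$, so $E\,\Xi^2\le Cn^2\zeta$.

Expand $\Sigma$ as in (16). It is a constant plus a combination of the $\hat t_F$ with coefficients $O(n^2)$. The coefficient of $\hat t_{K_2}$ is only $O(n)$. This is because the constant term of $\eta_e$ is $O(1/n)$, and two nonconstant terms with no overlap produce at least two edges. Lemma 8 now gives $\operatorname{Var}\Sigma=O(n)$.

We also need a lower bound on $E\Sigma$. We have $\partial_{1k}\partial_{12}U\ge0$, and by Lemma 7 its expectation is $(2s_Hu^{e_H-2}+o(1))/n$. Hence (10) gives
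$$E\Big[\eta_{12}\sum_{k\ge3}(X_{1k}-\pi_{1k})\Big]=\sum_{k\ge3}E\big[\pi_{1k}(1-\pi_{1k})\,\partial_{1k}\partial_{12}U\big]\ge c.$$
The inner sum on the left has second moment $O(n)$, by (9) and (10). By Cauchy–Schwarz, $E\eta_{12}^2\ge c/n$. Therefore $E\Sigma=\sum_eE[(1-\pi_e)\eta_e^2]\ge cn$.

The first inequality of (19), with $\gamma=i\xi uE\Sigma$, yields
$$|\psi(\xi)|\le Cn^{-1/5}.\tag{21}$$

**Step 3: inversion.** Use (21) on the windows of Step 2 and (20) elsewhere. For every fixed $K>0$ this gives
$$n\int_{K/n\le|\xi|\le M}|\psi(\xi)|\,d\xi\le\frac CK+o(1).$$
Let $\chi$ be continuous and integrable, with Fourier transform supported in $[-M,M]$. Fourier inversion and the convergence of $U/n$ give
$$nE\chi(U)\to\varphi(0)\int\chi,\qquad\sup_x\,n|E\chi(U-x)|\le C_\chi.$$
Since $M$ is arbitrary, bounding indicators of intervals above and below by such functions proves the lemma. ∎

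**Proof of Theorem 2.** Put $S=t(H,\cdot)-r^{e_H}$ and $\gamma=D_p'(r)/(dr^{d-1})>0$. Define
$$f(x)=\frac\gamma2\Big((x+r^{e_H})^{d/e_H}-r^d\Big).$$
By (3) and Finner's inequality,
$$\frac12\int D_p(W)-\frac12D_p(r)\ge f(S(W))+\frac\varepsilon2\|W-r\|_2^2.\tag{22}$$
The function $f$ is increasing, bounded on the range of $S$, and smooth near $0$, with $f(0)=0$ and $f'(0)=\lambda$. So we can choose $K>0$ with $f(x)\ge\lambda x-Kx^2$ on that range. Set
$$T=I'(p)\bar W+\lambda S-KS^2.$$
As in (4), $P_T$ is the exponential tilt of $G(n,p)$ by $\lambda n^2S$, conditioned on a noisy copy of $S$ being zero.

*The Hamiltonian $T$ is stable.* By (22),
$$\Psi_T(W)-\Psi_T(r)\le-\tfrac\varepsilon2\|W-r\|_2^2.$$
So $r$ is the unique maximizer and $L_T''(r)<0$. Next, AM–GM gives
$$r^{e_H-d_i}(y^{d_i}-r^{d_i})\le\frac{d_i}d\,r^{e_H-d}(y^d-r^d).$$
Summing over $i$ gives $\lambda S_r^\bullet(y)\le\gamma(y^d-r^d)$. By (1) and (3),
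$$T_r^\bullet(y)-2I(y)+2I(r)=\lambda S_r^\bullet(y)-D_p(y)+D_p(r)\le-\varepsilon(y-r)^2,$$
which is (A2).

*Change of measure.* Put $\eta=\lambda/(2K)$ and $U=n^2S(X)$. Then
$$P\big(0\le S(G(n,p))\le\eta\big)=(1-p)^{\binom n2}Z_n(T)\,E_T\big[e^{-\lambda U+KU^2/n^2};\ 0\le U\le\eta n^2\big].$$
On this range the integrand is at most $e^{-\lambda U/2}$. By Lemma 9, the expectation is $(1+o(1))\varphi(0)/(\lambda n)$.

Using (1) and $T'(r)=I'(r)$, we compute
$$L_T(r)=-\tfrac12D_p(r)-\tfrac12\log(1-p),\qquad A_T(r)=-L_T(r)+\mathcal A.$$
So (2) gives
$$(1-p)^{\binom n2}Z_n(T)=\exp\Big\{-\binom n2D_p(r)+n\mathcal A+B_0(T)+o(1)\Big\}.$$

Finally, (22) and the Chatterjee–Varadhan bound give
$$P\big(S(G(n,p))\ge\eta\big)\le\exp\big\{-n^2\big(\tfrac12D_p(r)+f(\eta)-o(1)\big)\big\},$$
which is negligible because $f(\eta)>0$. The theorem follows, with $C=e^{B_0(T)}\varphi(0)/\lambda$. ∎
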